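\documentclass[11pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\def\aq{A_{\mathfrak{q}}}
\newcommand{\frg}{\mathfrak{g}}
\newcommand{\frk}{\mathfrak{k}}
\newcommand{\frl}{\mathfrak{l}}
\newcommand{\frp}{\mathfrak{p}}
\newcommand{\frq}{\mathfrak{q}}
\newcommand{\frt}{\mathfrak{t}}
\newcommand{\fru}{\mathfrak{u}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbH}{\mathbb{H}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\caC}{\mathcal{C}}
\newcommand{\caL}{\mathcal{L}}
\newcommand{\wL}{\widehat{\Lambda}}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\DI}{DI}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Dirac series and the integral unitary dual of $U(p,q)$]{On the Dirac series and the integral unitary dual of $U(p,q)$}
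\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper classifies the irreducible unitary representations of $U(p,q)$ with integral infinitesimal character. If the infinitesimal character lies in $\rho+\bbZ^{p+q}$, they are weakly fair $\aq(\lambda)$ modules, as conjectured by Vogan. Otherwise $p=q$, and they are induced from unitary characters. We also compute the Dirac cohomology of every weakly fair $\aq(\lambda)$ module. This determines the Dirac series of $U(p,q)$ and proves a conjecture of Dong and Wong. The classification is deduced, through a functor to graded Hecke algebras, from $p$-adic theorems of Atobe--M\'inguez and Lo.
\end{abstract}

\subjclass[2020]{Primary 22E46; Secondary 22E50, 20C08.}
\keywords{Dirac cohomology, Dirac index, unitary representation, graded Hecke algebra, Arthur packet.}

\maketitle

\section{Introduction}

Let $G=U(p,q)$ with $p\geq q\geq 1$. Put $n=p+q$ and $K=U(p)\times U(q)$, and let $T$ be the diagonal torus. Write $\frg_0=\frk_0\oplus\frp_0$ for the Cartan decomposition, and omit the subscript for complexifications. We identify $\frt^*$ with $\bbC^n$ so that the characters of $T$ form the lattice $\bbZ^n$, and
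$$
\rho=\Big(\frac{n-1}{2},\frac{n-3}{2},\dots,\frac{1-n}{2}\Big).
$$
An infinitesimal character is then a multiset $\Lambda$ of $n$ numbers. It is \emph{integral} if all the differences of its entries are integers.

Let ${\rm Spin}_G$ be the spin module of the Clifford algebra of $\frp$, and let $\{Z_i\}$ be an orthonormal basis of $\frp_0$ for the trace form. For a $(\frg,K)$-module $\pi$, Parthasarathy's Dirac operator $D=\sum_i Z_i\otimes Z_i$ acts on $\pi\otimes{\rm Spin}_G$. Vogan's \emph{Dirac cohomology}
$$
H_D(\pi)=\ker D/(\ker D\cap{\rm Im}\,D)
$$
is a module for the spin double cover $\widetilde K$. It has an even and an odd part, whose difference $\DI(\pi)=H_D^+(\pi)-H_D^-(\pi)$ is the \emph{Dirac index}. The irreducible unitary modules with $H_D(\pi)\neq0$ form the \emph{Dirac series}. Let $\rho_c$ be the half sum of the positive compact roots, and let $E_\gamma$ be the $\widetilde K$-type of highest weight $\gamma$.

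\begin{thm}[Huang--Pand\v zi\'c \cite{HP}]\label{thm-HP}
If $\pi$ is irreducible and $E_\gamma$ occurs in $H_D(\pi)$, then $\pi$ has infinitesimal character $\gamma+\rho_c$.
\end{thm}

The weights of $\pi\otimes{\rm Spin}_G$ lie in $\rho-\rho_c+\bbZ^n$. Hence every Dirac series representation has $\Lambda\in\rho+\bbZ^n$.

Vogan conjectured that a unitary irreducible module of $U(p,q)$ is a weakly fair $\aq(\lambda)$ as soon as $\Lambda$ is a weight translate of $\rho$; see Trapa \cite{T}. For regular $\Lambda\in\rho+\bbZ^n$ this is a theorem of Salamanca-Riba \cite{Sa}. Wong and Zhang \cite{WZ} treated $q\leq2$. Dong and Wong \cite{DW} observed that the conjecture fails for $p=q$ if all integral $\Lambda$ are allowed, and they conjectured that it still holds for the Dirac series \cite[Conjecture 1.3]{DW}. Our first result covers all integral infinitesimal characters.

\begin{thm}\label{thm-main}
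Let $\pi$ be an irreducible $(\frg,K)$-module of $U(p,q)$ with integral infinitesimal character $\Lambda$.
\begin{itemize}
\item[(a)] Suppose that $\Lambda\in\rho+\bbZ^n$. Then $\pi$ is unitary if and only if it is a weakly fair $\aq(\lambda)$ module.
\item[(b)] Suppose that $\Lambda\notin\rho+\bbZ^n$. Then $p=q$, and $\pi$ is unitary if and only if
$$
\pi\cong{\rm Ind}_P^G\Big((\det/|\det|)^{k_1}\boxtimes\cdots\boxtimes(\det/|\det|)^{k_r}\Big),
$$
where $P$ is a parabolic subgroup with Levi factor $\prod_{i=1}^r GL(n_i,\bbC)$, the induction is normalized, and each $k_i+n_i$ is an odd integer.
\end{itemize}
\end{thm}

Thus Vogan's conjecture is true when ``weight'' means a character of $T$, and (b) lists all the exceptions to its wider reading. By the description of Arthur packets due to M\oe glin and Renard \cite{MR}, the theorem can be restated as follows: \emph{an irreducible representation of $U(p,q)$ with integral infinitesimal character is unitary if and only if it is of Arthur type}. For $U(p,q)$, this answers the question about real groups raised in the introduction of \cite{AM}.

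To state the result on Dirac cohomology we use the chains of \cite{DW}, normalized so that their entries are those of $\Lambda$. For $A-B\in\bbZ_{\geq0}$ put $[B,A]=\{B,B+1,\dots,A\}$. An $\aq(\lambda)$ module with Levi subgroup $\prod_{i=1}^rU(p_i,q_i)$ is recorded by an ordered list of signed chains
$$
\caC=(\Delta_1^{p_1,q_1},\dots,\Delta_r^{p_r,q_r}),\qquad \Delta_i=[B_i,A_i]\subset\tfrac{n-1}{2}+\bbZ,\qquad \#\Delta_i=p_i+q_i,
$$
and we denote it by $A(\caC)$; see Section \ref{sec-coho}.

\begin{definition}
A \emph{coloring} of $\caC$ is a family of decompositions $\Delta_i=P_i\sqcup Q_i$ with $\#P_i=p_i$, such that the $P_i$ are pairwise disjoint and the $Q_i$ are pairwise disjoint. Its \emph{weight} is $\mu=(\bigcup_iP_i\mid\bigcup_iQ_i)$, where each side is written in decreasing order. Let $c(\caC,\mu)$ be the number of colorings of weight $\mu$.
\end{definition}

\begin{thm}\label{thm-Dirac}
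The Dirac series of $U(p,q)$ consists exactly of the modules $A(\caC)$ for which $\caC$ is weakly fair and admits a coloring. For every weakly fair $\caC$,
\begin{equation}\label{eq-HD}
H_D(A(\caC))\cong\bigoplus_\mu c(\caC,\mu)\,E_{\mu-\rho_c},
\end{equation}
and no $\widetilde K$-type occurs in both $H_D^+(A(\caC))$ and $H_D^-(A(\caC))$.
\end{thm}

The main theorem of Dong and Wong \cite[Theorem 5.11]{DW} computes the Dirac index of these modules, and so gives the lower bound in \eqref{eq-HD}. Du \cite{Du} simplified their non-vanishing criterion in a smaller range. The Dirac cohomology itself was computed in the good range by Huang, Kang and Pand\v zi\'c \cite{HKP}, and for certain unipotent representations by Barbasch and Pand\v zi\'c \cite{BP}. Theorem \ref{thm-Dirac} proves \cite[Conjecture 1.3]{DW}. It also proves Huang's no-cancellation conjecture \cite[Conjecture 10.3]{H} for the unitary representations of $U(p,q)$.

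The proof of Theorem \ref{thm-main} passes through $p$-adic groups. Atobe and M\'inguez \cite{AM} showed that unitary representations of good parity of split $SO(2k+1)$ are of Arthur type, and Lo \cite{Lo} treated purely bad parity. Deng, Huang, Xu and Zhao \cite{DHXZ} matched Arthur packets of $U(p,q)$ with $p$-adic ones, and translation functors with Jacquet functors, by comparing spaces of Langlands parameters. We need a comparison which carries Hermitian forms, and for this we use the functor of Etingof, Freund and Ma \cite{EFM}. The idea of transporting unitarity by such functors is due to Ciubotaru and Trapa \cite{CT}; see also Chan and Wong \cite{CW} for $GL(n,\bbC)$. Here we let the rank of the Hecke algebra tend to infinity. Every $K$-type is then eventually seen, so unitarity passes in both directions. This allows us to lift M\oe glin's construction of Arthur packets to $U(p,q)$, and to reduce (a) to the regular case.

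Part (a) of Theorem \ref{thm-main} depends on the preprint \cite{AM}, and part (b) on the preprint \cite{Lo}. Both use Arthur's classification \cite{Ar}; see \cite{HD} for the weighted fundamental lemma on which it rests. Formula \eqref{eq-HD} uses no $p$-adic result. We do not classify the unitary representations with non-integral infinitesimal character.

Section \ref{sec-coho} collects facts on cohomological induction, and Section \ref{sec-Dirac} proves \eqref{eq-HD}. The functor is studied in Section \ref{sec-Hecke}, and the $p$-adic input is stated in Section \ref{sec-padic}. Section \ref{sec-Vogan} completes the proofs of both theorems.

\section{Cohomological induction}\label{sec-coho}

\subsection{Chains}
Let $\caC$ be a list of signed chains with $\sum p_i=p$ and $\sum q_i=q$, and put $n_i=p_i+q_i$. Let $\frq=\frl\oplus\fru$ be the $\theta$-stable parabolic subalgebra with Levi subgroup $L=\prod U(p_i,q_i)$ whose nilradical contains the roots $\epsilon_a-\epsilon_b$ with $a$ in an earlier factor than $b$. Let $\bbC_\lambda=\boxtimes_i\det^{\lambda_i}$, where
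$$
\lambda_i=A_i-\tfrac{n-1}{2}+n_1+\dots+n_{i-1}.
$$
With $S=\dim(\fru\cap\frk)$ and the functors $\caL_j$ of \cite{KV}, put
$$
A(\caC)=\aq(\lambda)=\caL_S(\bbC_\lambda),\qquad [\caC]=\sum_j(-1)^j[\caL_{S-j}(\bbC_\lambda)].
$$
The latter is an element of the Grothendieck group. The infinitesimal character is the multiset $\bigsqcup_i\Delta_i$. The list $\caC$ is
\begin{itemize}
\item \emph{good} if $B_i>A_{i+1}$ for all $i$, that is, if $\lambda_1\geq\dots\geq\lambda_r$;
\item \emph{weakly fair} if $A_i+B_i\geq A_{i+1}+B_{i+1}$ for all $i$;
\item \emph{mediocre} if, whenever $i<j$, we have $A_i\geq A_j$ or $B_i\geq B_j$.
\end{itemize}
Each condition implies the next one. Weakly fair modules are unitary \cite{KV}.

\begin{thm}[{Trapa \cite[Theorem 3.1, Lemma 3.5, Theorem 9.1]{T}}]\label{thm-Trapa}
Let $\caC$ be mediocre. Then $\caL_j(\bbC_\lambda)=0$ for $j\neq S$. Moreover, $A(\caC)$ is either zero, or irreducible and isomorphic to a weakly fair $\aq(\lambda)$ module.
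\end{thm}

For $t\in\bbZ_{\geq0}^r$, let $\caC_t$ be the list with chains $\Delta_i+t_i$ and the same signatures. By the \emph{path to $\bar t$} we mean the sequence of vectors which starts at $0$, increases the first coordinate in steps of one until it is $\bar t_1$, then does the same with the second coordinate, and so on. We will use
\begin{equation}\label{eq-tbar}
\bar t_i=(r-i)(d+2),\qquad d=\max_iA_i-\min_iB_i.
\end{equation}
Then $\caC_{\bar t}$ is good, and any two of its chains are separated by a gap. When a step of the path moves the $j$-th chain from $[B,A]$ to $[B+1,A+1]$, all the earlier chains lie strictly above $A+1$.

\subsection{Translation functors}
Let $V$ be the \emph{dual} of the defining representation of $G$. Let $X$ be a module of finite length with generalized infinitesimal character $\Lambda$, and let $m_b$ be the multiplicity of $b$ in $\Lambda$. Denote by $T_b^-X$ the summand of $X\otimes V$ in whose infinitesimal character one entry $b$ has been replaced by $b-1$. Similarly, $T_b^+X$ is the summand of $X\otimes V^*$ in which one $b-1$ has been replaced by $b$. These summands are zero if there is no such entry. The functors $T_b^\pm$ are exact and adjoint to each other, and $X\otimes V=\bigoplus_bT_b^-X$.

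\begin{lemma}\label{lemma-sl2}
Let $X\neq0$. If $m_{b-1}>m_b$, then $T_b^+X\neq0$. If $m_{b-1}=0$, then $(T_b^-)^{m_b}X\neq0$.
\end{lemma}

\begin{proof}
Choose a coherent family $\Theta$ with $\Theta(\Lambda)=[X]$; see \cite[Chapter 7]{V}. Then
$$
T_b^-\Theta(\nu)=\sum_{\nu_i=b}\Theta(\nu-\epsilon_i),\qquad T_b^+\Theta(\nu)=\sum_{\nu_i=b-1}\Theta(\nu+\epsilon_i).
$$
So $[X]$ is a non-zero vector of weight $m_b-m_{b-1}$ in a quotient of the $\mathfrak{sl}_2$-module $(\bbC^2)^{\otimes(m_b+m_{b-1})}$, with $T_b^\pm$ as the raising and lowering operators. Both claims follow.
\end{proof}

\begin{lemma}\label{lemma-translate}
Let $\Delta=[B,A]$ be a chain of $\caC$ of length $\ell$, and let $\caC^+$ be obtained by replacing it with $\Delta+1$. Assume that every other chain containing $A+1$ also contains $B$. Then
$$
T^-_{A+1}\cdots T^-_{B+2}T^-_{B+1}[\caC^+]=[\caC].
$$
The component of $[\caC^+]\otimes\bigwedge^\ell V$ with the infinitesimal character of $\caC$ is also $[\caC]$.
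\end{lemma}

\begin{proof}
The Euler characteristic $\caL=\sum(-1)^j\caL_{S-j}$ satisfies $\caL(Z)\otimes F=\caL(Z\otimes F|_L)$ for a finite-dimensional $G$-module $F$ \cite[Chapter VII]{KV}. By Pieri's rule for $L$, each expression in the lemma is therefore a sum over ways of lowering one copy of each of $B+1,\dots,A+1$ in $\caC^+$, without creating a repeated entry inside a chain.

Consider the chain in which $A+1$ is lowered. It contains $[B+1,A+1]$. To avoid repetitions, $A,A-1,\dots,B+1$ must be lowered in this same chain, and it cannot contain $B$. So it is $\Delta+1$. This choice occurs exactly once, and it gives $[\caC]$.
\end{proof}

\begin{lemma}\label{lemma-bottom}
Let $X=A(\caC)$ with $\caC$ good, and choose such a $\caC$ with as few chains as possible. Then $T^-_{B_i}X\neq0$ for every $i$.
\end{lemma}

\begin{proof}
Replace $\Delta_i$ by $\Delta_i-1$. This gives a weakly fair list $\caC'$, with character $\lambda'$. By Lemma \ref{lemma-translate} it suffices to show that $A(\caC')\neq0$. By the bottom layer theorem \cite[Section V.6]{KV}, this holds if $\lambda'+2\rho(\fru\cap\frp)$ is dominant for $K$.

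For $j<j'$, the $U(p)$-coordinates of this weight in the factors $j$ and $j'$ differ by
$$
\lambda'_j-\lambda'_{j'}+q_j+q_{j'}+2\sum_{j<h<j'}q_h.
$$
The same holds for $U(q)$, with $p_h$ in place of $q_h$. Now $\lambda'_j-\lambda'_{j'}\geq-1$, and equality forces $j=i$ and $\lambda_i=\lambda_{i+1}$. So dominance can fail only if $\lambda_i=\lambda_{i+1}$ and either $q_i=q_{i+1}=0$ or $p_i=p_{i+1}=0$. In that case $\Delta_i$ and $\Delta_{i+1}$ can be merged without changing $\lambda$ or $\fru\cap\frp$. This does not change $X$ \cite{VZ}, which contradicts minimality.
\end{proof}

\section{Dirac cohomology of weakly fair $\aq(\lambda)$ modules}\label{sec-Dirac}

In this section $\caC$ is weakly fair. Let $h(\caC,\mu)$ be the multiplicity of $E_{\mu-\rho_c}$ in $H_D(A(\caC))$.

\subsection{The Dirac index}
The next result is \cite[Theorem 5.11]{DW}. We include a short proof in the language of colorings.

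\begin{prop}\label{prop-index}
The coefficient of $E_{\mu-\rho_c}$ in $\DI(A(\caC))$ is $\pm c(\caC,\mu)$. If $(P_i,Q_i)$ is a coloring of weight $\mu$, then
$$
c(\caC,\mu)=\prod_{i<j}\binom{\#(\Delta_i\cap\Delta_j)}{\#(P_i\cap\Delta_j)}.
$$
\end{prop}

\begin{proof}
By \cite[Theorem 4.3]{DW}, the Dirac index is a signed sum over all decompositions $\Delta_i=P_i\sqcup Q_i$ with $\#P_i=p_i$, in which the terms singular for $K$ vanish. The remaining terms are the colorings. Up to a global sign, a coloring of weight $\mu$ contributes $E_{\mu-\rho_c}$ times the sign of the permutation that moves the entries of $\caC$ to their places in $\mu$.

Suppose that a coloring exists, so that no entry lies in three chains. Join two chains by an edge if they meet. This graph is a forest: in a cycle, the smallest of the tops $A_i$ would lie in $\Delta_i$ and in both of its neighbors.

Let $(P_i,Q_i)$ and $(P'_i,Q'_i)$ have the same weight. They differ by exchanging the colors of the two copies of some repeated entries. For $i\neq j$ put $\delta_{ij}=\#(P_i\cap\Delta_j)-\#(P_i'\cap\Delta_j)$. Then $\delta_{ij}=-\delta_{ji}$ and $\sum_{j\neq i}\delta_{ij}=0$. Removing leaves one at a time shows that all $\delta_{ij}$ vanish. Hence the number of exchanges in each $\Delta_i\cap\Delta_j$ is even. Each exchange is a transposition, so the two colorings have the same sign. Conversely, any exchanges with all $\delta_{ij}=0$ give a coloring of weight $\mu$. This proves the product formula.
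\end{proof}

\subsection{The upper bound}
Write $\frp=\frp^+\oplus\frp^-$ for the decomposition given by the Hermitian structure.

\begin{lemma}\label{lemma-tensor}
Let $X$ and $X^+$ be unitary modules of finite length, and let $F$ be finite-dimensional. If $X$ is a direct summand of $X^+\otimes F$, then $H_D(X)$ embeds in $H_D(X^+)\otimes F$ as a $\widetilde K$-module.
\end{lemma}

\begin{proof}
By Huang, Pand\v zi\'c and Renard \cite{HPR}, the Dirac cohomology of a unitary module is its total $\frp^+$-cohomology twisted by a fixed character of $\widetilde K$. The module $F$ has a $(\frk+\frp^+)$-stable filtration such that $\frp^+$ acts trivially on the successive quotients. By the long exact sequences, $H^*(\frp^+,X^+\otimes F)$ is isomorphic to a $K$-subquotient of $H^*(\frp^+,X^+)\otimes F$.
\end{proof}

\begin{thm}\label{thm-HD}
For all $\mu$ we have $h(\caC,\mu)=c(\caC,\mu)$. Moreover, $H_D^+(A(\caC))$ and $H_D^-(A(\caC))$ have no $\widetilde K$-type in common.
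\end{thm}

\begin{proof}
By Proposition \ref{prop-index}, both claims follow from $h(\caC,\mu)\leq c(\caC,\mu)$. For good $\caC$, equality holds by \cite[Section 5]{HKP}. We argue backwards along the path to \eqref{eq-tbar}, on which all lists are weakly fair.

Consider a step $\caC\to\caC^+$ which moves a chain $\Delta=[B,A]$ of length $\ell$, and assume the inequality for $\caC^+$. A chain of $\caC$ containing $A+1$ comes after $\Delta$. By weak fairness it contains $B$. So Lemma \ref{lemma-translate} and Theorem \ref{thm-Trapa} show that $A(\caC)$ is a direct summand of $A(\caC^+)\otimes\bigwedge^\ell V$.

By Theorem \ref{thm-HP} we may assume that $\mu=(P\mid Q)$, where $P$ and $Q$ are sets and $P\sqcup Q=\bigsqcup\Delta_i$ as multisets. In particular, no entry of $\caC$ occurs three times. By Lemma \ref{lemma-tensor} and Pieri's rule for $K$, the number $h(\caC,\mu)$ is at most the number of pairs $(\nu,\kappa^+)$ such that
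\begin{itemize}
\item $\nu\in\{0,1\}^n$ has $\ell$ ones, and both sides of $\mu+\nu$ are strictly decreasing;
\item $\kappa^+$ is a coloring of $\caC^+$ of weight $\mu+\nu$.
\end{itemize}
Comparing multisets, we see that $\nu$ raises exactly one copy of each $x\in\Delta$. Let $\sigma(x)\in\{P,Q\}$ be the side on which this copy lies. Since neither side of $\mu+\nu$ has a repetition,
\begin{equation}\label{eq-rule}
\text{if $x\in\Delta$ and $x+1$ occurs on the side $\sigma(x)$, then $x<A$ and $\sigma(x+1)=\sigma(x)$.}
\end{equation}
We now map the pairs injectively to the colorings of $\caC$ of weight $\mu$.

\smallskip
\noindent\textbf{Case 1.} \emph{No chain of $\caC$ contains $A+1$.}
Let $\kappa$ agree with $\kappa^+$ on the chains other than $\Delta$. If $x\in\Delta$ lies in a second chain, give it the color opposite to the one it has there. Otherwise give it the color of its side in $\mu$. The two sides of $\kappa$ are then $P$ and $Q$. Since the other chains have the correct signatures, so does $\Delta$. Thus $\kappa$ is a coloring of weight $\mu$.

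We claim that $\sigma(B)$ is the color of $B\in\Delta$ under $\kappa$. This is clear if $B$ occurs once. If it occurs twice, the copy which is not raised belongs to the second chain in $\kappa^+$, and the claim follows. For $B<x\leq A$, the side $\sigma(x)$ is determined by $\mu$ if $x$ occurs once, and equals $\sigma(x-1)$ by \eqref{eq-rule} if $x$ occurs twice. So $\kappa$ determines $\nu$. It then determines $\kappa^+$, whose weight and whose restriction to all chains but one are known.

\smallskip
\noindent\textbf{Case 2.} \emph{Some chain $\Delta'$ of $\caC$ contains $A+1$.}
Then $\Delta'\supset[B,A+1]$, so every $x\in\Delta$ occurs on both sides of $\mu$. No third chain contains $B$, and hence none contains $A+1$. By \eqref{eq-rule}, $\sigma$ is constant and equal to the side not containing $A+1$. So $\nu$ is unique, and $\mu+\nu$ arises from $\mu$ by interchanging the values $B$ and $A+1$. This interchange carries $\Delta+1$ to $\Delta$ and preserves each of the other chains. It therefore gives a bijection from the colorings of $\caC^+$ of weight $\mu+\nu$ to those of $\caC$ of weight $\mu$.
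\end{proof}

\begin{example}
For $U(3,2)$ take $\caC=(\{1\}^{1,0},\{0,1\}^{1,1},\{0\}^{1,0},\{-1\}^{0,1})$. The weight $\lambda+2\rho(\fru\cap\frp)=(1,1,1\mid0,-2)$ is dominant, so $A(\caC)\neq0$. The infinitesimal character $(1,0,-1\mid1,0)$ is allowed by Theorem \ref{thm-HP}. However, a coloring would need $Q_2=\{0,1\}$, so $H_D(A(\caC))=0$. Thus the coloring condition cannot be replaced by non-vanishing together with a condition on $\Lambda$ alone of the kind given by Theorem \ref{thm-HP}. Compare \cite[Remark 5.8]{DW} and \cite[Section 5]{Du}.\hfill\qed
\end{example}

\section{A functor to graded Hecke algebras}\label{sec-Hecke}

\subsection{The algebra}
Let $W_k$ be the group of signed permutations of $k$ letters. Denote its transpositions by $s_{ij}$ and its sign changes by $\gamma_i$, and put $s_i=s_{i,i+1}$. The graded Hecke algebra $\bbH_k$ of type $C_k$ with equal parameters is generated by $\bbC[W_k]$ and commuting elements $x_1,\dots,x_k$, subject to
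\begin{equation}\label{eq-relations}
\begin{aligned}
s_ix_i-x_{i+1}s_i&=1,&\qquad s_ix_j&=x_js_i\quad(j\neq i,i+1),\\
\gamma_kx_k+x_k\gamma_k&=1,&\qquad \gamma_kx_j&=x_j\gamma_k\quad(j<k).
\end{aligned}
\end{equation}
Its standard star operation (see \cite[Section 2]{BCT}) is given by $w^*=w^{-1}$ and $\widetilde x_i^{\,*}=-\widetilde x_i$, where
$$
\widetilde x_i=x_i-\frac12\Big(\gamma_i+\sum_{j>i}s_{ij}-\sum_{j<i}s_{ij}+\sum_{j\neq i}s_{ij}\gamma_i\gamma_j\Big).
$$
All $\bbH_k$-modules will be finite-dimensional. A module is \emph{unitary} if it has a positive definite $*$-invariant form. Its \emph{weights} are the joint eigenvalues of $(x_1,\dots,x_k)$.

Let $\Jac_yM$ be the generalized $y$-eigenspace of $x_1$ in $M$. It is a module for the copy of $\bbH_{k-1}$ on the indices $2,\dots,k$. On Grothendieck groups one has the usual relations coming from $GL(2)$ and $GL(3)$:
\begin{equation}\label{eq-Serre}
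\begin{aligned}
\Jac_y\Jac_z&=\Jac_z\Jac_y&&\text{if } y-z\neq\pm1,\\
\Jac_y^2\Jac_z+\Jac_z\Jac_y^2&=2\Jac_y\Jac_z\Jac_y&&\text{if } y-z=\pm1.
\end{aligned}
\end{equation}
The following is a standard property of highest derivatives; compare \cite[Section 2.2]{At}.

\begin{lemma}\label{lemma-derivative}
Let $y\neq0$, and let $M'$ be a simple $\bbH_{k-1}$-module with $\Jac_yM'=0$. Up to isomorphism there is at most one simple $\bbH_k$-module $M$ such that $M'$ embeds in $\Jac_yM$. It satisfies $\Jac_yM\cong M'$.
\end{lemma}

\begin{proof}
An eigenvector of $x_1$ in $\Hom_{\bbH_{k-1}}(M',\Jac_yM)$ exhibits $M$ as a quotient of
$$
I=\bbH_k\otimes_{\bbC[x_1]\otimes\bbH_{k-1}}(\bbC_y\otimes M').
$$
The weights of $I$ are obtained by inserting $y$ or $-y$ at some place in a weight of $M'$. The hypotheses give $\Jac_yI=1\otimes M'$. This module is simple and generates $I$. Hence the proper submodules of $I$ are those killed by $\Jac_y$, and their sum is the unique maximal submodule.
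\end{proof}

\subsection{The functor}
For an integer $N>0$, consider the character
$$
\chi_N=\det\nolimits^{-N-p}\boxtimes\det\nolimits^{-N-q-1}
$$
of $K$. For a number $b$, put $\widehat b=b+N+n/2$. The same notation applies to multisets. Let $X$ be a module of finite length with generalized infinitesimal character $\Lambda$, and put
$$
k=\sum_i\Lambda_i+p(N+p)+q(N+q+1).
$$
We take $N$ so large that this integer is non-negative. The center of $G$ then acts on $X\otimes V^{\otimes k}$ through $\chi_N$. Following \cite{EFM}, define
$$
\Phi_N(X)=\{v\in X\otimes V^{\otimes k}\mid gv=\chi_N(g)v\text{ for all }g\in K\}.
$$
This functor is exact, and
\begin{equation}\label{eq-Ktypes}
\Phi_N(X)=\bigoplus_{\tau\in\widehat K}\Hom_K(\tau,X)\otimes\Hom_K(\chi_N,\tau\otimes V^{\otimes k}).
\end{equation}
For a $K$-type $\tau$ of $X$, the second factor is non-zero exactly when $\tau\otimes\chi_N^{-1}$ is a polynomial representation. For fixed $\tau$, this holds for all large $N$. In particular, \emph{if $X\neq0$, then $\Phi_N(X)\neq0$ for all large $N$}.

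Number the tensor factors $0,1,\dots,k$. Let $W_k$ act on $V^{\otimes k}$ by permuting the factors, with $\gamma_i$ acting as ${\rm diag}(I_p,-I_q)$ on the $i$-th one. In terms of matrix units put $\Omega=\sum_{a,b}e_{ab}\otimes e_{ba}$. Write $\Omega=\Omega^{\frk}+\Omega^{\frp}$, where $\Omega^{\frp}=\sum_aZ_a\otimes Z_a$. Subscripts will indicate the factors on which these operators act. Set
$$
x_i=N+\frac12-\sum_{0\leq j<i}\Omega_{ji}.
$$

\begin{lemma}\label{lemma-action}
These operators make $\Phi_N(X)$ an $\bbH_k$-module, on which $\widetilde x_i=-\Omega^{\frp}_{0i}$. For every $b$,
\begin{equation}\label{eq-Jac}
\Jac_{\widehat b}\Phi_N(X)=\Phi_N(T_b^-X).
\end{equation}
\end{lemma}

\begin{proof}
All the operators commute with $K$. The $x_i$ commute with each other because $\Omega$ is $\frg$-invariant. For distinct $i,j\geq1$ we have
$$
\Omega_{ij}=s_{ij},\qquad\Omega^{\frk}_{ij}=\tfrac12s_{ij}(1+\gamma_i\gamma_j).
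$$
This gives all the relations \eqref{eq-relations} except the one between $\gamma_k$ and $x_k$. On vectors of $\Phi_N(X)$ we have, for $i\geq1$,
\begin{equation}\label{eq-Omegak}
\sum_{0\leq j\leq k,\ j\neq i}\Omega^{\frk}_{ji}=\sum_{e_{ab}\in\frk}e_{ba}^{(i)}\big(\chi_N(e_{ab})-e_{ab}^{(i)}\big)=N+\frac12-\frac{\gamma_i}{2}.
\end{equation}
Indeed, the middle expression is $(N+p)-p$ where $\gamma_i=1$, and $(N+q+1)-q$ where $\gamma_i=-1$. Since $\gamma_k$ commutes with $\Omega^{\frk}_{jk}$ and anticommutes with $\Omega^{\frp}_{jk}$, we get
$$
\gamma_kx_k+x_k\gamma_k=2\gamma_k\Big(N+\frac12-\sum_{j<k}\Omega^{\frk}_{jk}\Big)=1.
$$
Eliminating $\Omega^{\frk}_{0i}$ by means of \eqref{eq-Omegak} gives
$$
x_i=-\Omega^{\frp}_{0i}+\frac{\gamma_i}2+\frac12\sum_{j\geq1,\ j\neq i}s_{ij}(1+\gamma_i\gamma_j)-\sum_{1\leq j<i}s_{ij},
$$
that is, $\widetilde x_i=-\Omega^{\frp}_{0i}$.

The Casimir element has eigenvalue $\|\Lambda\|^2-\|\rho\|^2$ on $X$ and $n$ on $V$. So the only eigenvalue of $\Omega$ on $T_b^-X$ is $\frac12((b-1)^2-b^2-n)$, and the corresponding eigenvalue of $x_1$ is $\widehat b$. Finally, $x_2,\dots,x_k$ are the operators attached to the module $X\otimes V$. This proves \eqref{eq-Jac}.
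\end{proof}

\begin{prop}\label{prop-simple}
If $X$ is irreducible, then $\Phi_N(X)$ is simple or zero. If $X$ and $X'$ are irreducible with the same infinitesimal character and $\Phi_N(X)\cong\Phi_N(X')\neq0$, then $X\cong X'$.
\end{prop}

\begin{proof}
Put $R=U(\frg)\otimes\End(V^{\otimes k})$. Then $X\otimes V^{\otimes k}$ is a simple $R$-module. Given $v,v'\in\Phi_N(X)$ with $v\neq0$, choose $a\in R$ with $av=v'$. The average of $a$ over $K$ has the same property. So $\Phi_N(X)$ is simple or zero over $R^K$. Suppose that $X\not\cong X'$, and let $v\in\Phi_N(X)$ and $v'\in\Phi_N(X')$ be non-zero. The density theorem and averaging give $a\in R^K$ with $av=v$ and $av'=0$. So the two $R^K$-modules are not isomorphic.

It remains to show that each element of $R^K$ acts on $\Phi_N(X)$ as an element of $Z(\frg)\otimes\bbH_k$ which does not depend on $X$. Let $J$ be the left ideal of $R$ generated by the elements $Y\otimes1+1\otimes Y-\chi_N(Y)$ with $Y\in\frk$. It kills $\Phi_N(X)$. Filter $R$ by degree in $U(\frg)$. Modulo $J$ and terms of lower degree, an element of $R^K$ is determined by the image of its symbol in
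$$
\big(S(\frg)/\frk S(\frg)\otimes\End(V^{\otimes k})\big)^K.
$$
This is the space of $K$-equivariant polynomial maps $\frp\to\End(V^{\otimes k})$. By the first fundamental theorem of invariant theory for $GL(p)\times GL(q)$, it is spanned by the maps
$$
\xi\longmapsto\prod_a\tr(\xi^{2j_a})\cdot w\cdot\prod_{i=1}^k(\xi^{(i)})^{l_i},\qquad w\in W_k,
$$
where $\xi^{(i)}$ is the action of $\xi$ on the $i$-th factor. The traces come from symbols of elements of $Z(\frg)$, and $\xi^{(i)}$ is the symbol of $\Omega^{\frp}_{0i}$. Taking $K$-invariants is exact, so induction on the degree and Lemma \ref{lemma-action} finish the proof.
\end{proof}

\begin{prop}\label{prop-unitary}
Let $X$ be irreducible with real infinitesimal character. If $X$ is unitary, then every $\Phi_N(X)$ is unitary. Conversely, if $\Phi_N(X)$ is unitary for infinitely many $N$, then $X$ is unitary.
\end{prop}

\begin{proof}
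The Cartan involution of $G$ is inner, so $X$ has a non-degenerate invariant Hermitian form \cite{ALTV}. Tensor it with the standard positive definite $K$-invariant form on $V^{\otimes k}$, and restrict to $\Phi_N(X)$. The result is non-degenerate and $W_k$-invariant. Each $Z_a$ is skew-adjoint on $X$ and self-adjoint on $V$. Hence $\widetilde x_i=-\Omega^{\frp}_{0i}$ is skew-adjoint, and the form is $*$-invariant. This gives the first claim.

If $\Phi_N(X)$ is unitary, then our form is definite, because an invariant form on a simple module is unique up to a scalar. The sum \eqref{eq-Ktypes} is orthogonal, and its second factors are positive definite. Any two $K$-types of $X$ contribute to it when $N$ is large. So the form on $X$ is definite, with the same sign, on any two isotypic components.
\end{proof}

\begin{lemma}\label{lemma-lift}
Let $X$ be irreducible with $\Phi_N(X)\neq0$. Assume that $m_{b-1}>m_b$ and $\widehat b\neq0$. Let $M$ be a simple $\bbH_{k+1}$-module with $\Jac_{\widehat b}M\cong\Phi_N(X)$ and $\Jac^2_{\widehat b}M=0$. Then $M\cong\Phi_N(X')$ for an irreducible $X'$ such that $X$ embeds in $T_b^-X'$.
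\end{lemma}

\begin{proof}
By Lemma \ref{lemma-sl2}, $T_b^+X$ has an irreducible quotient $X'$. By adjunction, $X$ embeds in $T_b^-X'$. So $\Phi_N(X)$ embeds in $\Jac_{\widehat b}\Phi_N(X')$. Now apply Proposition \ref{prop-simple} and Lemma \ref{lemma-derivative}.
\end{proof}

\section{Arthur packets of $p$-adic $SO(2k+1)$}\label{sec-padic}

Fix a $p$-adic field $F$, and let $G_k$ be the split group $SO(2k+1,F)$. By Borel \cite{Bo} and Lusztig \cite{Lu}, the simple $\bbH_k$-modules with real weights correspond to the irreducible subquotients of the principal series $|\cdot|^{y_1}\times\dots\times|\cdot|^{y_k}\rtimes1$ with all $y_i$ real. By Barbasch and Moy \cite{BM1,BM2}, one side is unitary if and only if the other is.

We normalize this bijection so that the weights are the exponents of the normalized Jacquet module. The other convention differs by the automorphism $w\mapsto\det(w)w$, $x_i\mapsto-x_i$, which commutes with $*$. On Grothendieck groups, $\Jac_y$ then corresponds to the $|\cdot|^y$-derivative of \cite{At,AM}. We identify the two sides from now on.

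Let $S_a$ be the irreducible $a$-dimensional representation of $SL(2,\bbC)$. An Arthur parameter of $G_k$ which is trivial on the Weil group has the form $\psi=\bigoplus_{i=1}^sS_{a_i}\boxtimes S_{b_i}$. Its \emph{blocks} are the intervals $[B_i,A_i]$, where
$$
A_i=\frac{a_i+b_i}2-1,\qquad B_i=\frac{a_i-b_i}2.
$$
Note that $B_i$ may be negative. For $t\in\bbZ^s_{\geq0}$, let $\psi_t$ be the parameter with blocks $[B_i+t_i,A_i+t_i]$. We write $\Pi_\psi$ for the Arthur packet. Its members are unitary \cite[Theorem 2.2.1]{Ar}.

\begin{thm}\label{thm-AM}
Let $M$ be a simple unitary $\bbH_k$-module. Then $M$ belongs to an Arthur packet in each of the following cases.
\begin{itemize}
\item[(a)] \emph{(Atobe--M\'inguez \cite[Theorem 1.1]{AM})} Its weights lie in $(\frac12+\bbZ)^k$.
\item[(b)] \emph{(Lo \cite{Lo})} Its weights lie in $\bbZ^k$.
\end{itemize}
\end{thm}

These are special cases of the cited theorems: $M$ has good parity in (a), and purely bad parity in (b). We also need the following results of M\oe glin. For (a) see \cite[Section 4]{Mo}. For (b) and (c) see \cite[Sections 2.4 and 3.2, and Theorem 1.2]{At}.

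\begin{thm}\label{thm-Moeglin}
Let $M$ be a simple $\bbH_k$-module with a real weight $(y_1,\dots,y_k)$, and assume that $M$ belongs to an Arthur packet $\Pi_\psi$.
\begin{itemize}
\item[(a)] The infinitesimal characters of $M$ and $\psi$ agree. That is, $\psi$ is trivial on the Weil group, and as multisets
$$
\{\pm y_1,\dots,\pm y_k\}=\bigsqcup_i\ \bigsqcup_{a\in[|B_i|,A_i]}[-a,a].
$$
\item[(b)] If all $B_i\in\bbZ$, then each block has even multiplicity, and $\Pi_\psi=\{M\}$.
\item[(c)] Suppose that all $B_i\in\frac12+\bbZ$ and $B_1\geq\dots\geq B_s$. Let $\bar t\in\bbZ_{\geq0}^s$ satisfy $B_s+\bar t_s>0$ and $B_i+\bar t_i>A_{i+1}+\bar t_{i+1}$ for $i<s$. Then there are $M_t\in\Pi_{\psi_t}$, for $t$ on the path to $\bar t$, with $M_0=M$ and the following property. If a step $t\to t'$ moves a block from $[B,A]$ to $[B+1,A+1]$, then
$$
M_t=\Jac_{A+1}\cdots\Jac_{B+2}\Jac_{B+1}M_{t'}.
$$
\end{itemize}
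\end{thm}

In the notation of \cite{At}, we have $M=\pi(\mathcal E)$, and the $M_t$ are the intermediate terms in the definition of $\pi(\mathcal E)$. By the last formula their cuspidal supports consist of real unramified characters, so they too are Hecke algebra modules.

Let $\sigma_i$ be the Speh representation of $GL(a_ib_i,F)$ attached to the $i$-th block. An exponent of $\sigma_i$ along the Borel subgroup lists the numbers $B_i+u-v$, for $0\leq u<b_i$ and $0\leq v<a_i$, in an order compatible with the product order on the pairs $(u,v)$. Thus it begins with $B_i$, and its second term, if any, is $B_i\pm1$. A positive number $y\in B_i+\bbZ$ occurs in it $\#\{a\in[|B_i|,A_i]\mid a\geq y\}$ times. The next lemma is the argument behind \cite[Proposition 8.3]{X2}.

\begin{lemma}\label{lemma-shuffle}
Let $M\in\Pi_\psi$, and suppose that $\Jac_{y_j}\cdots\Jac_{y_1}M\neq0$ with all $y_i>0$. Then $(y_1,\dots,y_j)$ is a shuffle of initial pieces, possibly empty, of exponents of $\sigma_1,\dots,\sigma_s$. In particular, if $y>0$ and $\Jac_y^eM\neq0$, then at least $e$ blocks have $B_i=y$.
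\end{lemma}

\begin{proof}
By \cite[Theorem 2.2.1]{Ar}, the sum of the members of $\Pi_\psi$ having the same character of the component group as $M$ is a linear combination of endoscopic transfers of stable characters $\Theta_{\psi'}\boxtimes\Theta_{\psi''}$, where $\psi=\psi'\oplus\psi''$. Twisted transfer is injective on stable characters, and it takes $\Theta_{\psi'}$ to the twisted character of the product of the $\sigma_i$ belonging to $\psi'$.

By \cite[Section 6]{X1}, ordinary transfer intertwines $\Jac_y\boxtimes1+1\boxtimes\Jac_y$ with $\Jac_y$. Twisted transfer intertwines $\Jac_y$ with the operation which extracts the part $|\cdot|^y\boxtimes(\,\cdot\,)\boxtimes|\cdot|^{-y}$ of the Jacquet module. Hence $(y_1,\dots,y_j)$ is a shuffle of two sequences, which begin exponents of the products attached to $\psi'$ and $\psi''$ respectively. The geometric lemma for general linear groups now gives the result.
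\end{proof}

\section{Vogan's conjecture on $\widehat{U(p,q)}$}\label{sec-Vogan}

Let $\pi$ be irreducible with integral infinitesimal character $\Lambda$. The compact part of the Levi factor of a minimal parabolic subgroup of $G$ is $U(1)^q\times U(p-q)$. By the subquotient theorem, $\Lambda$ consists of $q$ pairs with integral sums, together with $p-q$ entries in $\frac{n-1}2+\bbZ$. So there are two possibilities:
\begin{itemize}
\item $\Lambda\in\rho+\bbZ^n$, and then $\wL\subset\frac12+\bbZ$;
\item $p=q$ and $\Lambda\in\bbZ^n$, and then $\wL\subset\bbZ$.
\end{itemize}
By \eqref{eq-Jac}, the coordinates of all the weights of $\Phi_N(\pi)$ lie in the same coset of $\bbZ$ as $\wL$.

\subsection{The Arthur parameter of $\Phi_N(\pi)$}
Put $C=\{\frac12,\frac32,\dots,p-q-\frac32\}$. This set is empty if $p-q\leq1$.

\begin{lemma}\label{lemma-blocks}
Let $N$ be large, and suppose that $\Phi_N(\pi)\in\Pi_\psi$. Then the blocks of $\psi$ fall into two families. The \emph{high} blocks have $B_i>0$ and satisfy $\bigsqcup[B_i,A_i]=\wL$. The \emph{low} blocks satisfy $\bigsqcup[|B_i|,A_i]=C$.
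\end{lemma}

\begin{proof}
Let $(y_1,\dots,y_k)$ be a weight of $\Phi_N(\pi)$. Starting from $\wL$, successively lower an entry $y_1$, an entry $y_2$, and so on, each by one. By \eqref{eq-Jac} the result is $\widehat{\Lambda'}$, where $\Lambda'$ is the infinitesimal character of an irreducible module containing the $K$-type $\chi_N$. By Frobenius reciprocity, that module is a subquotient of a principal series induced from the restriction of $\chi_N$ to $U(1)^q\times U(p-q)$. Hence
$$
\widehat{\Lambda'}=\{z_1,-1-z_1,\dots,z_q,-1-z_q\}\sqcup\{-\tfrac12,-\tfrac32,\dots,\tfrac12-(p-q)\}
$$
for some $z_1,\dots,z_q$.

For $y$ in the coset of $\wL$, the number of $j$ with $y_j=y$ is
$$
\#\{a\in\wL\mid a\geq y\}-\#\{a\in\widehat{\Lambda'}\mid a\geq y\}.
$$
Let $y\geq0$, and add these numbers for $y$ and $-y$. All $n$ entries of $\wL$ are at least $-y$, and each pair $\{z,-1-z\}$ contributes $2$ to the subtracted terms. The sum is therefore $\#\{a\in\wL\sqcup C\mid a\geq y\}$. By Theorem \ref{thm-Moeglin}(a),
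$$
\bigsqcup_i[|B_i|,A_i]=\wL\sqcup C.
$$
For large $N$ there is a gap between $C$ and $\wL$. So each interval $[|B_i|,A_i]$ lies in one of them, and this defines the two families.

It remains to show that the high blocks have $B_i>0$. Let $y=\min\wL$ and $d=\max\Lambda-\min\Lambda$. Starting from $\pi$, use the functors $T_b^-$ to lower all the entries by one, beginning with the smallest. By Lemma \ref{lemma-sl2} the result is non-zero. Do this $d+1$ times. The final module does not depend on $N$, so $\Phi_N$ does not kill it when $N$ is large. By \eqref{eq-Jac}, $\Phi_N(\pi)$ thus has a weight whose first $n(d+1)$ coordinates are at least $y-d>0$, and include $y$ exactly $n$ times.

By Lemma \ref{lemma-shuffle}, only blocks with $B_i>0$ contribute to these coordinates. A low block contributes no $y$. Therefore
$$
n\leq\sum_{i\text{ high},\ B_i>0}\#[|B_i|,A_i].
$$
The same sum over all high blocks equals $n$. So every high block has $B_i>0$.
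\end{proof}

\subsection{The case $\Lambda\in\rho+\bbZ^n$}

\begin{proof}[Proof of Theorem \ref{thm-main}(a)]
Weakly fair modules are unitary. Conversely, let $\pi$ be unitary and let $N$ be large. By Propositions \ref{prop-simple} and \ref{prop-unitary}, $M=\Phi_N(\pi)$ is simple and unitary. By Theorem \ref{thm-AM}(a), it lies in a packet $\Pi_\psi$.

Order the blocks by decreasing $B_i$. By Lemma \ref{lemma-blocks}, the high blocks come first. Write them as $\widehat\Delta_1,\dots,\widehat\Delta_r$, so that $\Lambda=\bigsqcup\Delta_i$. Define $\bar t_1,\dots,\bar t_r$ by \eqref{eq-tbar} for the chains $\Delta_i$. There are only finitely many possibilities for the low blocks, so shifts bounded independently of $N$ make them positive, disjoint and decreasing. For large $N$ they then still lie below $\wL$. Thus Theorem \ref{thm-Moeglin}(c) applies. We follow its path only while the high blocks move.

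\medskip
\noindent\underline{\bf Claim 1}\ \emph{For each $t$ on this part of the path, $M_t\cong\Phi_N(X_t)$ for an irreducible $X_t$ with infinitesimal character $\bigsqcup(\Delta_i+t_i)$, where $X_0=\pi$. If a step $t\to t'$ moves a chain from $[B,A]$ to $[B+1,A+1]$, then $X_t$ embeds in $T^-_{A+1}\cdots T^-_{B+1}X_{t'}$.}

\smallskip
\noindent{\bf Proof of Claim 1.}
Suppose that $X_t$ has been found. The earlier chains lie above $A+1$, and the later ones begin at or below $B$. So exactly one block of $\psi_{t'}$ begins at $\widehat B+1$, and none begins at a point $y$ with $\widehat B+1<y\leq\widehat A+1$. By Lemma \ref{lemma-shuffle},
\begin{equation}\label{eq-vanish}
\Jac^2_{\widehat B+1}M_{t'}=0,\qquad\Jac_yM_{t'}=0\quad\text{for }\widehat B+1<y\leq\widehat A+1.
\end{equation}
Put $\ell=A-B+1$ and $M^{(j)}=\Jac_{\widehat B+j}\cdots\Jac_{\widehat B+1}M_{t'}$ for $0\leq j\leq\ell$. These modules are non-zero, since $M^{(\ell)}=M_t$. We assert that
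\begin{equation}\label{eq-square}
\Jac^2_{\widehat B+j+1}M^{(j)}=0\qquad(0\leq j<\ell).
\end{equation}
For $j=0$ this is part of \eqref{eq-vanish}. For $j\geq1$ put $y=\widehat B+j+1$. The first relation in \eqref{eq-Serre} and \eqref{eq-vanish} give $\Jac_yM^{(j-1)}=0$. The second relation then gives $\Jac_y^2\Jac_{y-1}M^{(j-1)}=0$, which is \eqref{eq-square}. Applying Lemma \ref{lemma-derivative} to a simple submodule of $M^{(j+1)}$, we see by induction that every $M^{(j)}$ is simple.

No chain $\Delta_i+t_i$ begins in $[B+1,A+1]$, and one of them ends at $A$. So the multiplicities in the infinitesimal character of $X_t$ satisfy
$$
m_B\geq m_{B+1}\geq\dots\geq m_A>m_{A+1}.
$$
We apply Lemma \ref{lemma-lift} to $M^{(\ell-1)},\dots,M^{(0)}$ in turn, with $b=A+1,\dots,B+1$. Its hypothesis on multiplicities is $m_A>m_{A+1}$ at the first step. At each later step one entry $b$ has just been raised, so the hypothesis reads $m_{b-1}>m_b-1$, which also holds. This produces $X_{t'}$ and proves Claim 1.

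\medskip
Let $X$ be the last of the modules $X_t$. Its infinitesimal character $\bigsqcup(\Delta_i+\bar t_i)$ is regular. Both $X$ and the $\Delta_i$ may depend on $N$. However, $\Lambda$ has only finitely many decompositions into chains, and only finitely many irreducible modules have a given infinitesimal character. So we may assume that $X$ and $(\Delta_1,\dots,\Delta_r)$ are the same for infinitely many $N$.

\medskip
\noindent\underline{\bf Claim 2}\ \emph{There are signatures $(p_i,q_i)$ such that $X\cong A(\caC_{\bar t})$, where $\caC=(\Delta_1^{p_1,q_1},\dots,\Delta_r^{p_r,q_r})$.}

\smallskip
\noindent{\bf Proof of Claim 2.}
For infinitely many $N$, the module $\Phi_N(X)$ lies in an Arthur packet, and hence is unitary. By Proposition \ref{prop-unitary}, $X$ is unitary. Salamanca-Riba's theorem \cite{Sa} says that an irreducible unitary module with regular infinitesimal character in $\rho+\bbZ^n$ is a good $\aq(\lambda)$. Write $X=A(\caC')$, where $\caC'$ is good and has as few chains as possible.

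The intervals $\Delta_i+\bar t_i$ are separated by gaps, so each chain of $\caC'$ lies in one of them. Let $b$ be the smallest entry of a chain of $\caC'$. By Lemma \ref{lemma-bottom}, $T_b^-X\neq0$. Hence $\Jac_{\widehat b}\Phi_N(X)\neq0$ for large $N$. By Lemma \ref{lemma-shuffle}, $b$ is the smallest entry of some $\Delta_i+\bar t_i$. Thus the chains of $\caC'$ are exactly the $\Delta_i+\bar t_i$, which proves Claim 2.

\medskip
Now go back along the path. At each step the hypothesis of Lemma \ref{lemma-translate} holds, since the earlier chains lie above $A+1$ and the later ones begin at or below $B$. So the composite of the translation functors in Claim 1 takes $[X]=[\caC_{\bar t}]$ to $[\caC]$. By Claim 1, $\pi$ is a composition factor of the resulting module. The smallest entries of the $\Delta_i$ decrease weakly, so $\caC$ is mediocre. By Theorem \ref{thm-Trapa}, $\pi\cong A(\caC)$, and this is isomorphic to a weakly fair $\aq(\lambda)$ module.
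\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-Dirac}]
A member of the Dirac series has $\Lambda\in\rho+\bbZ^n$ by Theorem \ref{thm-HP}. So it is a weakly fair $A(\caC)$ by Theorem \ref{thm-main}(a). The remaining assertions follow from Theorems \ref{thm-Trapa} and \ref{thm-HD}.
\end{proof}

\subsection{The remaining integral infinitesimal characters}

\begin{proof}[Proof of Theorem \ref{thm-main}(b)]
We have seen that $p=q$ and $\Lambda\in\bbZ^n$. Let $\mathcal S$ be the set of multisets $\{\Delta_1,\dots,\Delta_r\}$ of intervals such that $\Lambda=\bigsqcup_i(\Delta_i\sqcup\Delta_i)$. An interval of length $n_i$ and midpoint $k_i/2$ consists of integers exactly when $k_i+n_i$ is odd. Hence $\mathcal S$ indexes the induced representations in (b) with infinitesimal character $\Lambda$.

These representations are unitary. By M\oe glin and Renard \cite{MR}, each of them is irreducible and is the only member of its Arthur packet; see also \cite[Section 1.1]{DHXZ}. Its Langlands parameter is the one attached to the Arthur parameter, and this determines the intervals. So we have $\#\mathcal S$ inequivalent irreducible unitary modules with infinitesimal character $\Lambda$.

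On the other hand, fix a large $N$. By Proposition \ref{prop-simple}, $\Phi_N$ is injective on the finite set of irreducible modules with infinitesimal character $\Lambda$. If $\pi$ is a unitary one, then $\Phi_N(\pi)$ lies in a packet $\Pi_\psi$, by Proposition \ref{prop-unitary} and Theorem \ref{thm-AM}(b). By Lemma \ref{lemma-blocks} and Theorem \ref{thm-Moeglin}(b), the blocks of $\psi$ are $\widehat\Delta_1,\widehat\Delta_1,\dots,\widehat\Delta_r,\widehat\Delta_r$ for some member of $\mathcal S$, and $\Pi_\psi$ has one element. So there are at most $\#\mathcal S$ irreducible unitary modules with infinitesimal character $\Lambda$, and the list is complete.
\end{proof}

\begin{thebibliography}{DHXZ}

\bibitem[ALTV]{ALTV} J.~Adams, M.~van Leeuwen, P.~Trapa, D.~Vogan, \emph{Unitary representations of real reductive groups}, Ast\'erisque \textbf{417} (2020).

\bibitem[Ar]{Ar} J.~Arthur, \emph{The endoscopic classification of representations: orthogonal and symplectic groups}, Amer. Math. Soc. Colloq. Publ. \textbf{61}, 2013.

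\bibitem[At]{At} H.~Atobe, \emph{Construction of local $A$-packets}, J. Reine Angew. Math. \textbf{790} (2022); arXiv:2012.07232.

\bibitem[AM]{AM} H.~Atobe, A.~M\'inguez, \emph{Unitary dual of $p$-adic split $SO_{2n+1}$ and $Sp_{2n}$: the good parity case (and slightly beyond)}, arXiv:2505.09991.

\bibitem[BCT]{BCT} D.~Barbasch, D.~Ciubotaru, P.~Trapa, \emph{Dirac cohomology for graded affine Hecke algebras}, Acta Math. \textbf{209} (2012).

\bibitem[BM1]{BM1} D.~Barbasch, A.~Moy, \emph{A unitarity criterion for $p$-adic groups}, Invent. Math. \textbf{98} (1989).

\bibitem[BM2]{BM2} D.~Barbasch, A.~Moy, \emph{Reduction to real infinitesimal character in affine Hecke algebras}, J. Amer. Math. Soc. \textbf{6} (1993).

\bibitem[BP]{BP} D.~Barbasch, P.~Pand\v zi\'c, \emph{Dirac cohomology of unipotent representations of $Sp(2n,\mathbb R)$ and $U(p,q)$}, J. Lie Theory \textbf{25} (2015).

\bibitem[Bo]{Bo} A.~Borel, \emph{Admissible representations of a semi-simple group over a local field with vectors fixed under an Iwahori subgroup}, Invent. Math. \textbf{35} (1976).

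\bibitem[CW]{CW} K.~Y.~Chan, K.~D.~Wong, \emph{On the Lefschetz principle for $GL(n,\mathbb C)$ and $GL(m,\mathbb Q_p)$}, preprint, 2023.

\bibitem[CT]{CT} D.~Ciubotaru, P.~Trapa, \emph{Functors for unitary representations of classical real groups and affine Hecke algebras}, Adv. Math. \textbf{227} (2011).

\bibitem[DHXZ]{DHXZ} T.~Deng, C.~Huang, B.~Xu, Q.~Zhao, \emph{Relating Arthur packets of real unitary groups and $p$-adic symplectic and orthogonal groups}, arXiv:2603.16314.

\bibitem[DW]{DW} C.-P.~Dong, K.~D.~Wong, \emph{On the Dirac series of $U(p,q)$}, arXiv:2003.07165.

\bibitem[Du]{Du} C.~Du, \emph{On the nonvanishing condition for $\aq(\lambda)$ of $U(p,q)$ in the mediocre range}, arXiv:2405.03216.

\bibitem[EFM]{EFM} P.~Etingof, R.~Freund, X.~Ma, \emph{A Lie-theoretic construction of some representations of the degenerate affine and double affine Hecke algebras of type $BC_n$}, Represent. Theory \textbf{13} (2009).

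\bibitem[HD]{HD} C.~Halleck-Dub\'e, \emph{The weighted fundamental lemma for non-split groups}, arXiv:2611.26750.

\bibitem[H]{H} J.-S.~Huang, \emph{Dirac cohomology, elliptic representations and endoscopy}, in: Representations of reductive groups, Progr. Math. \textbf{312}, Birkh\"auser, 2015.

\bibitem[HKP]{HKP} J.-S.~Huang, Y.-F.~Kang, P.~Pand\v zi\'c, \emph{Dirac cohomology of some Harish-Chandra modules}, Transform. Groups \textbf{14} (2009).

\bibitem[HP]{HP} J.-S.~Huang, P.~Pand\v zi\'c, \emph{Dirac cohomology, unitary representations and a proof of a conjecture of Vogan}, J. Amer. Math. Soc. \textbf{15} (2002).

\bibitem[HPR]{HPR} J.-S.~Huang, P.~Pand\v zi\'c, D.~Renard, \emph{Dirac operators and Lie algebra cohomology}, Represent. Theory \textbf{10} (2006).

\bibitem[KV]{KV} A.~Knapp, D.~Vogan, \emph{Cohomological induction and unitary representations}, Princeton University Press, 1995.

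\bibitem[Lo]{Lo} C.-H.~Lo, \emph{On unitary representations of $p$-adic $Sp_{2n}$ and $SO_{2n+1}$ of purely bad parity}, arXiv:2610.41742.

\bibitem[Lu]{Lu} G.~Lusztig, \emph{Affine Hecke algebras and their graded version}, J. Amer. Math. Soc. \textbf{2} (1989).

\bibitem[Mo]{Mo} C.~M\oe glin, \emph{Comparaison des param\`etres de Langlands et des exposants \`a l'int\'erieur d'un paquet de Langlands}, J. Lie Theory \textbf{19} (2009).

\bibitem[MR]{MR} C.~M\oe glin, D.~Renard, \emph{Sur les paquets d'Arthur des groupes unitaires et quelques cons\'equences pour les groupes classiques}, arXiv:1804.06121.

\bibitem[Sa]{Sa} S.~Salamanca-Riba, \emph{On the unitary dual of real reductive Lie groups and the $\aq(\lambda)$ modules: the strongly regular case}, Duke Math. J. \textbf{96} (1999).

\bibitem[T]{T} P.~Trapa, \emph{Annihilators and associated varieties of $\aq(\lambda)$ modules for $U(p,q)$}, Compositio Math. \textbf{129} (2001).

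\bibitem[V]{V} D.~Vogan, \emph{Representations of real reductive Lie groups}, Progr. Math. \textbf{15}, Birkh\"auser, 1981.

\bibitem[VZ]{VZ} D.~Vogan, G.~Zuckerman, \emph{Unitary representations with non-zero cohomology}, Compositio Math. \textbf{53} (1984).

\bibitem[WZ]{WZ} K.~D.~Wong, H.~Zhang, \emph{The unitary dual of $U(n,2)$}, arXiv:2401.15660.

\bibitem[X1]{X1} B.~Xu, \emph{On the cuspidal support of discrete series for $p$-adic quasisplit $Sp(N)$ and $SO(N)$}, Manuscripta Math. \textbf{154} (2017).

\bibitem[X2]{X2} B.~Xu, \emph{On M\oe glin's parametrization of Arthur packets for $p$-adic quasisplit $Sp(N)$ and $SO(N)$}, Canad. J. Math. \textbf{69} (2017).

\end{thebibliography}

\end{document}
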